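\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\Ls}{\mathrm{L}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Heat}{\mathcal{H}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\p}{\mathbb{S}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Dy}{\mathcal{D}}
\newcommand{\ee}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Singular solutions of fractional heat equations\\ in moving Lipschitz domains: a sharp solvability criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study nonlocal heat equations of order $2s\in[1,2)$ with singular boundary data, in the region above a moving graph that is Lipschitz for the natural parabolic metric. The problem is well posed for continuous data. Our main result is that it is solvable with data in some $L^p$, with nontangential estimates, if and only if the second differences of the graph satisfy a Carleson condition. This is the nonlocal counterpart of the theorem of Lewis and Murray for the heat equation, and of its converse by Bortz, Hofmann, Martell and Nystr\"om. The kernel is only assumed to be even and comparable to that of the fractional Laplacian. In contrast with the case of smooth domains, we show that the blow-up rate of the data cannot be taken to be a power of the distance to the boundary.
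\end{abstract}

\tableofcontents

\section{Introduction}

A solution of a fractional heat equation that vanishes outside a domain can still carry data on the lateral boundary, provided that it blows up there. This was first understood for elliptic equations \cite{Ab,AGV}. Chan, G\'omez-Castro and V\'azquez \cite{CGV} built the parabolic theory, in which the datum is the boundary limit of $u/u^\star$ for a reference solution $u^\star$. They assume that the domain is fixed and that its Green function decays like a power of the distance to the boundary. For the restricted fractional Laplacian, this is the behaviour in a smooth cylinder.

How rough may the boundary be, and how may it move? For the classical equation the answer is known in graph domains. Dahlberg's theorem \cite{Da} on harmonic measure extends to Lipschitz cylinders \cite{FS}, but not to all moving graphs of class $\mathrm{Lip}(1,1/2)$ \cite{KW}. Lewis and Murray \cite{LM} proved that half a time derivative in BMO is sufficient for $L^p$ solvability; see also \cite{HL}. Bortz, Hofmann, Martell and Nystr\"om \cite{BHMN} proved that it is necessary.

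For the fractional Laplacian, Armstrong, Bogdan and Rutkowski \cite{ABR} obtained the Martin representation of caloric functions in Lipschitz cylinders. Colombo, Fern\'andez-Real and Ros-Oton \cite{CFR} recently proved an elliptic Dahlberg theorem by means of the Pohozaev identity. We know of no $L^p$ theory for singular data on moving boundaries, in either direction. Here we give the complete characterisation for graph domains.

\subsection{The evolution problem}

Let $n\ge1$, $\alpha=2s\in[1,2)$, and
\[
\Ls u(x)=\mathrm{PV}\!\int_{\re^n}\big(u(x)-u(x+y)\big)K(y)\,dy,\qquad K(y)=K(-y),\qquad \Lambda^{-1}\le |y|^{n+\alpha}K(y)\le\Lambda .
\]
We write points as $X=(t,x)=(\zeta,z)$, where $\zeta=(t,x')\in\Gamma:=\re\times\re^{n-1}$ and $z=x_n$. On $\Gamma$ we use the metric $\|\zeta\|=|t|^{1/\alpha}+|x'|$. Its balls $B(\zeta,r)$ have volume $cr^d$, with $d=n-1+\alpha$. The domain is
\begin{equation}\label{eq:dom}
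\Omega=\{z>\psi(\zeta)\},\qquad |\psi(\zeta)-\psi(\xi)|\le\Lambda\|\zeta-\xi\|.
\end{equation}
This is the class that is invariant under the scaling of the equation. For $s<1/2$ it would contain only cylinders, which is why we take $s\ge1/2$. Put $\delta(X)=z-\psi(\zeta)$ and $A(\zeta,r)=(\zeta,\psi(\zeta)+r)$.

By a \emph{solution} we mean a function $u$ that is continuous in $\Omega$, vanishes outside $\Omega$, is integrable against $(1+|x|)^{-n-\alpha}$ locally in time, and satisfies $u_t+\Ls u=0$ in $\Omega$ in the sense of distributions.

Let $U$ be the bounded function with $U_t+\Ls U+U=1$ in $\Omega$ and $U=0$ outside; see \eqref{eq:U}. Let $\hat U$ be its analogue for $-\partial_t+\Ls$. We abbreviate $U(\zeta;r)=U(A(\zeta,r))$. The reference solution and the boundary operator are
\[
u^\star=e^t\,\partial_{x_n}U,\qquad \E u(\zeta)=\lim_{r\to0}\frac{u(A(\zeta,r))}{u^\star(A(\zeta,r))}.
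\]
The problem is to find a solution with $\E u=h$.

\subsection{Main results and plan of the paper}

Continuous data require nothing beyond \eqref{eq:dom}.

\begin{theorem}\label{thm:cont}
The function $u^\star$ is a solution, positive in $\Omega$, and $u^\star\asymp e^tU/\delta$ where $0<\delta\le1$. For every $h\in C_c(\Gamma)$ there is a unique solution $u=\Heat[h]$ such that $u=0$ for $t$ sufficiently negative, $u/u^\star$ is bounded in $\Omega$, and $\E u=h$ with uniform convergence. It has the form
\begin{equation}\label{eq:rep}
\Heat[h](X)=e^t\int_\Gamma\M(X,\xi)\,h(\xi)\,dm(\xi),
\end{equation}
where $\M$ is the kernel of Proposition~\ref{prop:M} and $m$ is a measure on $\Gamma$ with
\begin{equation}\label{eq:m}
m(B(\zeta,r))\asymp r^{n-1}\,U(\zeta;r)\,\hat U(\zeta;r),\qquad 0<r\le1 .
\end{equation}
\end{theorem}

In a smooth cylinder $U\asymp\delta^s$, and we recover the rate $\delta^{s-1}$ of \cite{CGV}. We call $m$ the \emph{contact measure}. It plays the role of caloric measure.

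Let $\Delta_v\psi(\zeta)=2\psi(\zeta)-\psi(\zeta+v)-\psi(\zeta-v)$. We say that $\psi$ is \emph{regular} if
\begin{equation}\label{eq:reg}
\sup_{\zeta_0\in\Gamma,\ 0<r\le1}\ \fint_{B(\zeta_0,r)}\int_{\|v\|<r}|\Delta_v\psi(\zeta)|^2\,\frac{dv}{\|v\|^{d+2}}\,d\zeta<\infty .
\end{equation}
This is the Lewis--Murray condition for the present scaling, written in the manner of Strichartz \cite{St}. We write $m\in A_\infty$ if $m=w\,d\zeta$ and, for some $q>1$, we have $(\fint_Bw^q)^{1/q}\le C\fint_Bw$ on all balls of radius at most $1$. The nontangential maximal function is
\[
\mathcal N F(\xi)=\sup\{|F(X)|:\ X=(\zeta,z),\ \|\zeta-\xi\|<\delta(X)<1\}.
\]

\begin{theorem}\label{thm:main}
Let $1/2\le s<1$ and let $\Omega$ be as in \eqref{eq:dom}. The following are equivalent.
\begin{enumerate}
\item[(a)] $\psi$ is regular.
\item[(b)] $m\in A_\infty$.
\item[(c)] For some $p\in(1,\infty)$ we have $\|\mathcal N(\Heat[h]/u^\star)\|_{L^p(\Gamma)}\le C\|h\|_{L^p(\Gamma)}$ for all $h\in C_c(\Gamma)$.
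\end{enumerate}
The constants in each statement depend only on $n,s,\Lambda$ and on the constants in either of the others. When they hold, $\Heat$ extends to all $h\in L^p(\Gamma)$. The function $\Heat[h]$ is then a solution, the estimate in (c) holds, and $\Heat[h]/u^\star\to h$ nontangentially almost everywhere.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(i)] Statement (c) holds for every time-independent $\psi$. If $s=1/2$, it holds for every $\psi$ satisfying \eqref{eq:dom}.
\item[(ii)] If $s>1/2$, there are domains \eqref{eq:dom} in which (c) fails for every $p$.
\item[(iii)] If $U\asymp\delta^\gamma$ and $\hat U\asymp\delta^{\hat\gamma}$ where $0<\delta\le1$, then $\gamma+\hat\gamma=2s$ and $\psi$ is regular.
\end{enumerate}
\end{corollary}

One might expect that $u^\star$ can be replaced by $\delta^{s-1}$ when $\psi$ is regular. The next result, with $\gamma=1-s$, shows that it cannot. This phenomenon is absent for the heat equation, where $u^\star=1$ is always available.

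\begin{theorem}\label{thm:cantor}
Let $1/2<s<1$ and $\gamma>0$. There is a regular $\psi=\psi(t)$ such that, for every $c>0$, no nonnegative solution satisfies $u\ge c\,\delta^{-\gamma}$ on $\{-1\le t\le0,\ 0<\delta<c\}$.
\end{theorem}

Our proof does not use layer potentials, an extension problem or a Pohozaev identity. We lower a random path of the process generated by $-\Ls$ until it touches the graph, and $m$ is the law of the point of contact. Thus $m$ is the gradient of a convex functional of $\psi$. The link between the location of a maximum and the derivative of its expectation is known; see Pimentel \cite{Pi}. Comparing $\psi$ with its translates gives, formally, $\int\Delta_v\psi\,dm\ge0$. After integration in $v$, this single quantity controls both the entropy of $m$ and the square function of $\psi$. The first bound leads to (a)$\Rightarrow$(b), and the second to (b)$\Rightarrow$(a). The use of sums over scales to detect $A_\infty$ goes back to \cite{FKP}, and our stopping-time construction follows the pattern of \cite{DS}.

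Section~\ref{sec:semi} contains the estimates for the heat semigroup, and Section~\ref{sec:contact} those for $m$. In Section~\ref{sec:exist} we prove Theorem~\ref{thm:cont} and (b)$\Leftrightarrow$(c). Section~\ref{sec:transl} contains the translation argument, from which we deduce (a)$\Leftrightarrow$(b) in Section~\ref{sec:proof}. The examples are in Section~\ref{sec:ex}.

\medskip
\noindent\textbf{Notation.} Unless stated otherwise, implicit constants depend only on $n,s,\Lambda$ and on the implicit constants in the hypotheses. Let $r_j=2^{-j}$. For $j\ge0$, the family $\Dy_j$ consists of the products of a dyadic time interval of length $2^{-\lfloor j\alpha\rfloor}$ and a dyadic cube of side $r_j$ in $\re^{n-1}$. These families are nested. For $Q\in\Dy_j$ we write $r(Q)=r_j$, and $\zeta_Q$ is its centre. For a ball or a cube we put $\langle m\rangle_Q=m(Q)/|Q|$. We use freely the John--Nirenberg inequality and the standard characterisations of $A_\infty$ for doubling weights \cite{Gr}.

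\section{The heat semigroup near a moving boundary}\label{sec:semi}

Let $Y$ be the L\'evy process with generator $-\Ls$ and $Y_0=0$. By \cite{CK}, its density satisfies
\[
g_t(x)\asymp t\,(t^{1/\alpha}+|x|)^{-n-\alpha}.
\]
We use two further standard facts. One is the L\'evy system formula, by which jumps of size $y$ occur at rate $K(y)\,dy$. The other concerns the process killed outside a ball of radius $r$: at times $\asymp r^\alpha$, its density is $\gtrsim r^{-n}$ between points of the concentric ball of radius $r/2$.

Under $\Pb_X$, let $Z_\tau=(t-\tau,x+Y_\tau)$, let $T$ be the exit time of $Z$ from $\Omega$, and let $\mathbf e$ be an independent exponential variable of mean one. We set
\begin{equation}\label{eq:U}
S(X,r)=\Pb_X(T>r^\alpha),\qquad U(X)=\Pb_X(T>\mathbf e).
\end{equation}
Hats refer to the process $(t+\tau,x+Y_\tau)$, for which all statements hold as well. If $z'\ge z+\Lambda\|\zeta'-\zeta\|$, translation by $(\zeta'-\zeta,z'-z)$ maps $\Omega$ into itself. Therefore
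\begin{equation}\label{eq:cone}
S((\zeta',z'),r)\ge S((\zeta,z),r),\qquad U(\zeta',z')\ge U(\zeta,z).
\end{equation}
This monotonicity takes the place of the backward Harnack inequality. Otherwise, the arguments of this section are those used for cylinders in \cite{BKK,BGR}.

\begin{lemma}\label{lem:S}
Let $X=(\zeta,z)\in\Omega$ and $T_r=T\wedge r^\alpha\wedge\inf\{\tau:|Y_\tau|\ge r\}$. There is $\theta>0$ such that
\begin{align}
&S(X,r)\asymp S(X,2r)\asymp\Pb_X(T_r<T)\asymp r^{-\alpha}\Ex_XT_r, &&r>0,\label{eq:S1}\\
&\textstyle\sum_{j\ge0}2^{-j\alpha}S(A(\zeta,2^jr),R)\lesssim S(A(\zeta,r),R),&&r,R>0,\label{eq:S2}\\
&S(X,R)\asymp S(X,r)\,S(A(\zeta,r),R),&&\delta(X)\le r\le R,\label{eq:S3}\\
&(\delta(X)/r)^\alpha\lesssim S(X,r)\lesssim(\delta(X)/r)^\theta,&&\delta(X)\le r.\label{eq:S4}
\end{align}
\end{lemma}

\begin{proof}
Apply Dynkin's formula to a smooth function of $(\tau,y)$ that vanishes at the origin and equals $1$ where $\tau\ge r^\alpha$ or $|y|\ge r$. This gives $S(X,r)\le\Pb_X(T_r<T)\lesssim r^{-\alpha}\Ex_XT_r$.

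Let $W_j\subset\re^n$ be the ball of radius $2^jr$ centred at $C_02^jr\,e_n$, with $C_0$ large. By the L\'evy system formula,
\[
\Pb_X(T_r<T,\ Y_{T_r}\in W_j)\gtrsim2^{-j\alpha}r^{-\alpha}\Ex_XT_r .
\]
From $W_0$ the process survives for a time $(2r)^\alpha$ with probability $\gtrsim1$. Hence $r^{-\alpha}\Ex_XT_r\lesssim S(X,2r)\le S(X,r)$, which proves \eqref{eq:S1}. In particular $S(A(\zeta,r),r)\gtrsim1$. Using all the $W_j$ and \eqref{eq:cone}, we get
\[
S(X,R)\gtrsim S(X,r)\sum_{j\ge0}2^{-j\alpha}S(A(\zeta,2^jr),R).
\]
This gives \eqref{eq:S2} and the lower bounds in \eqref{eq:S3} and \eqref{eq:S4}.

Next, $\Pb_X(T_r<T,\ |Y_{T_r}|\ge2^jr)\lesssim2^{-j\alpha}S(X,r)$. For $\delta(X)\le r\le R$, the Markov property and \eqref{eq:cone} therefore give
\[
S(X,2R)\le\Ex_X[S(Z_{T_r},R);\,T_r<T]\lesssim S(X,r)\sum_{j\ge0}2^{-j\alpha}S(A(\zeta,C2^jr),R).
\]
By \eqref{eq:S1} and \eqref{eq:S2}, this is the upper bound in \eqref{eq:S3}.

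Finally let $\delta=\delta(X)$. At a time $\tau<T$, the rate of jumps out of $\Omega$ is $\gtrsim\sum_{j\ge0}(2^j\delta)^{-\alpha}1_{\{\tau<T_{2^j\delta}\}}$. The process is killed at most once, so \eqref{eq:S1} gives $\sum_jS(X,2^j\delta)\lesssim1$. Thus $S(X,2^j\delta)\lesssim1/j$, and iteration of \eqref{eq:S3} gives the upper bound in \eqref{eq:S4}.
\end{proof}

Since $e^{-1}S(X,1)\le U(X)\le\Ex_XT_1+\Pb_X(T_1<T)$, we have $U\asymp S(\cdot,1)$. Consequently $U(\zeta;r)\asymp U(\xi;r')$ when $\|\zeta-\xi\|\lesssim r\asymp r'$, and $U(\zeta;r)\asymp1$ for $r\ge1$. Moreover
\begin{equation}\label{eq:Uratio}
\Big(\frac rR\Big)^{\alpha}\lesssim\frac{U(\zeta;r)}{U(\zeta;R)}\lesssim\Big(\frac rR\Big)^{\theta}\quad(r\le R\le1),\qquad\quad S(X,r)\lesssim\frac{U(X)}{U(\zeta;r)}\quad(r>0).
\end{equation}
The last inequality can be reversed when $\delta(X)\lesssim r\lesssim1$.

Let $\p(X_1,X_2)$, for $t_1>t_2$, be the density at $x_2$ of the killed process $Z$ started at $X_1$. By time reversal, it is also the density at $x_1$ of the killed forward process started at $X_2$. Inequalities between densities are understood almost everywhere.

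\begin{lemma}\label{lem:heat}
With $\sigma^\alpha=t_1-t_2$,
\[
\p(X_1,X_2)\lesssim S(X_1,\sigma)\,\hat S(X_2,\sigma)\,g_{\sigma^\alpha}(x_1-x_2).
\]
The reverse inequality holds if $|x_1-x_2|\lesssim\sigma$.
\end{lemma}

\begin{proof}
On $\{T_{\sigma/2}<T\}$, the law of $Y_{T_{\sigma/2}}$ has mass $\lesssim S(X_1,\sigma)$. On $\{|y|>\sigma\}$ it has density $\lesssim S(X_1,\sigma)g_{\sigma^\alpha}(y)$. The Markov property at $T_{\sigma/2}$ gives $\p(X_1,X_2)\lesssim S(X_1,\sigma)g_{\sigma^\alpha}(x_1-x_2)$. Combine this and its dual version through the Chapman--Kolmogorov equation at the middle time.

For the lower bound use the upward jump of the previous proof. With probability $\gtrsim S(X_1,\sigma)$, the process is alive at time $\sigma^\alpha/3$ and within $2\sigma$ of $x_1+C\sigma e_n$. The same holds for the forward process from $X_2$. If $C$ is large, the middle third of the path can be confined to a ball of radius $\asymp\sigma$ that stays inside $\Omega$.
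\end{proof}

\section{The contact measure}\label{sec:contact}

\subsection{Definition and kernel estimates}

A \emph{path} is a c\`adl\`ag curve $t\mapsto(\zeta_t,z_t)$, $a\le t\le b$, where $\zeta_t$ has time coordinate $t$. We identify paths that differ by a vertical translation. Let $\Pi_\zeta$ be the law of the curve traced by $Z$ from $(\zeta,0)$ during the time $\mathbf e$, without killing at the boundary, and let
\[
\Pi=\int_\Gamma\Pi_\zeta\,d\zeta .
\]
Under $\Pi$ the pair $(a,b)$ has law $e^{-(b-a)}da\,db$, the horizontal position at any given time is distributed according to Lebesgue measure, and the increments are those of $Y$. Hence $\Pi$ is invariant under translations of $\Gamma$ and under time reversal. It does not depend on $\psi$. We write $\Pi[F;E]$ for the integral of $F$ over an event $E$.

Put $H=\sup_t(\psi(\zeta_t)-z_t)$. Increments of $Y$ have densities, so the suprema over two separated time intervals are almost everywhere different. Thus the supremum is reached at a single time. By \eqref{eq:S4}, a process started on the graph goes below it immediately. By the strong Markov property and time reversal, the time of the supremum is therefore neither an endpoint nor a jump time. We denote by $\pi\in\Gamma$ the corresponding point $\zeta_t$ and define
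\[
m(E)=\Pi(\pi\in E).
\]
The \emph{height} of a point $\zeta_t$ of the path is $\hgt(\zeta_t)=H-\psi(\zeta_t)+z_t\ge0$. Note that $U(\zeta,z)=\Pi_\zeta(H<z)$. Note also that the contact measure of $\psi(\cdot-v)$ is the translate of $m$ by $v$.

For $X=(\zeta,z)\in\Omega$ and $\xi\in\Gamma$ with time coordinate $t_\xi<t$, we write
\[
\sigma=(t-t_\xi)^{1/\alpha},\qquad\rho=\delta(X)+\|\zeta-\xi\|.
\]

\begin{proposition}\label{prop:M}
Estimate \eqref{eq:m} holds, so $m$ is doubling. There is a kernel $\M\ge0$, vanishing unless $X\in\Omega$ and $t>t_\xi$, such that for almost every $\zeta$
\begin{equation}\label{eq:Mdef}
\Pi_\zeta(H\in dz,\ \pi\in d\xi)=\M((\zeta,z),\xi)\,dz\,dm(\xi).
\end{equation}
It satisfies
\begin{equation}\label{eq:M}
\M(X,\xi)\lesssim e^{-\sigma^\alpha}\,\frac{S(X,\sigma)}{\hat U(\xi;\sigma)}\,\frac{\sigma^\alpha}{\rho^{n+\alpha}},
\end{equation}
and the reverse inequality holds when $\rho\lesssim\sigma\lesssim1$.
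\end{proposition}

\begin{proof}
Fix a dyadic cube $Q$ with $r(Q)=\ee$ and centre $\xi$. Let $A(\xi,0)=(t_\xi,x_\xi)$ and $t_\pm=t_\xi\pm3\ee^\alpha$. Let $E_Q$ be the event that $T>\mathbf e$ and that the minimum of $\delta(Z)$ on $[0,\mathbf e]$ is at most $\ee$ and is attained above $Q$. Then
\begin{equation}\label{eq:EQ}
\Pb_X(E_Q)=\Pi_\zeta(z-\ee\le H<z,\ \pi\in Q),\qquad\int\Pb_X(E_Q)\,dX=\ee\,m(Q).
\end{equation}

\emph{Step 1. Upper bounds.} Let $V_Q$ be the event that $Z$ enters the box $\{A(\xi',r):\xi'\in\overline Q,\ 0\le r\le\ee\}$ before time $T\wedge\mathbf e$. By the strong Markov property, $\Pb_X(E_Q)\lesssim\Pb_X(V_Q)U(\xi;\ee)$.

If $t_-<t\le t_+$, then $\Pb_{(t,y)}(V_Q)\lesssim\ee^ng_{\ee^\alpha}(y-x_\xi)$. Indeed, after entering the box, the free process is with probability $\gtrsim1$ still within $C\ee$ of $x_\xi$ at time $t_-$, and we may estimate this by the heat kernel over a time $\asymp\ee^\alpha$. For $t>t_+$ it follows that
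\begin{equation}\label{eq:V}
\Pb_X(V_Q)\lesssim e^{-(t-t_+)}\ee^n\int\p(X,(t_+,y))\,g_{\ee^\alpha}(y-x_\xi)\,dy .
\end{equation}
By duality, $\int e^{-(t-t_+)}\p(X,(t_+,y))\,dX=\hat U(t_+,y)$. By \eqref{eq:cone} and \eqref{eq:S2}, the integral of $\hat U(t_+,y)g_{\ee^\alpha}(y-x_\xi)$ is $\lesssim\hat U(\xi;\ee)$. The starting times $t_-<t\le t_+$ contribute $\lesssim\ee^{n+\alpha}\lesssim\ee^n\hat U(\xi;\ee)$. Therefore
\begin{equation}\label{eq:Vint}
\int\Pb_X(V_Q)\,dX\lesssim\ee^n\,\hat U(\xi;\ee).
\end{equation}
This gives the upper bound $m(Q)\lesssim\ee^{n-1}U(\xi;\ee)\hat U(\xi;\ee)$.

Now let $\ee\ll\sigma$ and insert Lemma~\ref{lem:heat} in \eqref{eq:V}. Where $|y-x_\xi|\le\sigma$ we use $g_{\sigma^\alpha}(x-y)\asymp g_{\sigma^\alpha}(x-x_\xi)$ and \eqref{eq:S2}. Elsewhere we use $g_{\ee^\alpha}\asymp(\ee/\sigma)^\alpha g_{\sigma^\alpha}$ and \eqref{eq:S4}. We obtain
\begin{equation}\label{eq:EQup}
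\Pb_X(E_Q)\lesssim e^{-\sigma^\alpha}\ee^n\,S(X,\sigma)\,\hat S(A(\xi,\ee),\sigma)\,g_{\sigma^\alpha}(x-x_\xi)\,U(\xi;\ee).
\end{equation}

\emph{Step 2. Lower bounds.} Let $\p^\ee$ be the heat kernel of $\Omega+\ee e_n$, and let $W$ be the ball of radius $\ee$ centred at $x_\xi+C_0\ee e_n$. Start the process in $W$ at time $t_+$. With probability $\gtrsim1$ it does the following. It stays near $W$, jumps to a small neighbourhood of $A(\xi,\ee/2)$ lying above $Q$, jumps back within a time $c\ee^\alpha$, and stays near $W$ until $t_-$. It then survives in $\Omega+\ee e_n$ with probability $\gtrsim U(\xi;\ee)$. Hence, for $t>t_+$,
\[
\Pb_X(E_Q)\gtrsim e^{-(t-t_+)}\,U(\xi;\ee)\int_W\p^\ee(X,(t_+,y))\,dy .
\]
Integration in $X$ completes the proof of \eqref{eq:m}. By Lemma~\ref{lem:heat}, we also get the reverse of \eqref{eq:EQup} when $\rho\lesssim\sigma\lesssim1$ and $\ee$ is small compared with $\sigma$ and $\delta(X)$.

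\emph{Step 3. The kernel.} We have $\sigma+|x-x_\xi|\asymp\rho$. By \eqref{eq:Uratio} and \eqref{eq:m}, estimate \eqref{eq:EQup} says that $\Pb_X(E_Q)/(\ee\,m(Q))$ is bounded by the right-hand side of \eqref{eq:M}. Step 2 gives the reverse bound in the stated range. The measure $d\zeta\,\Pi_\zeta(H\in dz,\pi\in d\xi)$ is carried by the open set $\{X\in\Omega,\ t>t_\xi\}$. Test \eqref{eq:EQ} against a continuous function with compact support in this set, sum over $Q\in\Dy_j$, divide by $\ee=r_j$, and let $j\to\infty$. This gives \eqref{eq:Mdef} and both bounds.
\end{proof}

\begin{corollary}\label{cor:M}
For $X\in\Omega$ and $D>0$,
\begin{equation}\label{eq:tail}
\int_{\{\rho\ge D\}}\M(X,\xi)\,dm(\xi)\lesssim\frac{U(X)}D,\qquad\quad\M(X,\xi)\lesssim\frac{(\rho\wedge1)^\alpha}{\rho^{n+\alpha}\,\hat U(\zeta;\rho)} .
\end{equation}
Moreover $\partial_{x_n}U=\int\M(\cdot,\xi)\,dm(\xi)\lesssim U/\delta$, and the reverse inequality holds where $\delta\lesssim1$.
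\end{corollary}

\begin{proof}
The pointwise bound follows from \eqref{eq:M} and \eqref{eq:Uratio}. For the integral bound, consider the set of $\xi$ where $\rho$ and $\sigma\le\rho$ have given dyadic sizes, and put $\rho_1=\rho\wedge1$.

If $\sigma\le1$, this set is covered by $O((\rho/\sigma)^{n-1})$ balls of radius $\sigma$. Each contributes at most $C\sigma^\alpha S(X,\sigma)\rho^{-n-\alpha}\sigma^{n-1}U(\xi;\sigma)$. Since $\Ex_XT_r$ increases with $r$, \eqref{eq:S1} and \eqref{eq:Uratio} give
\[
\sigma^\alpha S(X,\sigma)\lesssim\rho^\alpha\,U(X)/U(\zeta;\rho_1),\qquad U(\xi;\sigma)\lesssim(\sigma/\rho_1)^\theta\,U(\zeta;\rho_1).
\]
The total is $\lesssim(\sigma/\rho_1)^\theta U(X)/\rho$. If $\sigma>1$, the total is $\lesssim e^{-c\sigma^\alpha}U(X)/\rho$. Now sum over $\sigma$ and $\rho$.

The formula for $\partial_{x_n}U$ follows from \eqref{eq:Mdef}. Its upper bound is the case $D=\delta(X)$. Its lower bound comes from the region $\rho\asymp\sigma\asymp\delta(X)$.
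\end{proof}

\subsection{Paths with two near contacts}

\begin{lemma}\label{lem:near}
For every Borel set $E\subset\Gamma$, $0<D\le1$ and $\kappa>0$,
\[
\Pi\big(\pi\in E,\ \text{some point $\xi$ of the path has }\|\xi-\pi\|\ge D\text{ and }\hgt(\xi)<\kappa\big)\lesssim m(E)\,\frac\kappa D .
\]
\end{lemma}

\begin{proof}
We may assume that $\kappa\le D/10$.

\emph{Step 1.} Let $X=(\zeta,z)$ with $0<\delta(X)\le D$. Let $J(X)$ be the probability that $T>\mathbf e$ and that $Z$ visits $\{\delta\le2\kappa\}$, before time $\mathbf e$, above a point outside $B(\zeta,D/2)$. We claim that
\begin{equation}\label{eq:J}
J(X)\lesssim U(X)\,\kappa/D .
\end{equation}
Lower the graph to $\psi'=\psi-(D/2-\|\cdot-\zeta\|)_+$, and let $U'$ be the corresponding function. Then $U'\le U(\cdot+De_n)$. Put $V=U'-U'(\cdot-2\kappa e_n)$ and $r=D/32$. The Markov property gives $J(X)\le\Ex_X[V(Z_{T_r});\,T_r<T]$.

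If $|Y_{T_r}|\le2r$, the point $Z_{T_r}$ lies at least $3D/8$ above the graph of $\psi'$. By Corollary~\ref{cor:M}, $V(Z_{T_r})\lesssim\kappa\,U(\zeta;D)/D$. This bound on a finite difference holds at every point, by \eqref{eq:cone}. By the L\'evy system formula, the event $|Y_{T_r}|>2r$ contributes at most
\[
C\,\Ex_XT_r\ \sup_{|t'-t|\le r^\alpha}\int\frac{V(t',y)\,dy}{(r+|y-x|)^{n+\alpha}} .
\]
Move the difference in $V$ onto the weight. The integral is then at most
\[
C\kappa\int\frac{U'(t',y)\,dy}{(r+|y-x|)^{n+\alpha+1}}\lesssim\kappa\,r^{-\alpha-1}U(\zeta;r),
\]
by \eqref{eq:S2}. Now \eqref{eq:S1} and \eqref{eq:Uratio} give \eqref{eq:J}.

\emph{Step 2.} It suffices to treat a dyadic cube $E=Q$ with $r(Q)=\ee\ll\kappa$. By time reversal we may assume that $\xi$ is earlier than $\pi$, so that $Z$ visits it afterwards. Give each path all the vertical positions for which the minimum of $\delta$ lies in $(0,\ee]$. This multiplies its measure by $\ee$. Now use the strong Markov property at the entrance in the box of $V_Q$, together with \eqref{eq:Vint} and \eqref{eq:J}. The resulting measure is
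\[
\lesssim\ee^n\,\hat U(\zeta_Q;\ee)\,U(\zeta_Q;\ee)\,\kappa/D\asymp\ee\,m(Q)\,\kappa/D.\qedhere
\]
\end{proof}

Let $\psi_1=\psi+f$ be a second graph satisfying \eqref{eq:dom}, with contact point $\pi_1$ and contact measure $m_1$. Along the path, $\pi_1$ maximises $f-\hgt$. Hence the quantity $\Theta=f(\pi_1)-f(\pi)$ satisfies
\begin{equation}\label{eq:Theta}
\Theta\ge\hgt(\pi_1)\ge0,\qquad\Theta\ge f(\xi)-f(\pi)-\hgt(\xi)\quad\text{for every point $\xi$ of the path.}
\end{equation}
The first inequality and Lemma~\ref{lem:near} give
\begin{equation}\label{eq:move}
\Pi\big(\pi\in E,\ \|\pi_1-\pi\|\ge D,\ \Theta<\kappa\big)\lesssim m(E)\,\kappa/D,\qquad0<D\le1 .
\end{equation}
The same holds with the roles of the two graphs exchanged, since this does not change $\Theta$. The second inequality in \eqref{eq:Theta} gives a bound in the opposite direction.

\begin{lemma}\label{lem:lower}
Let $Q,Q'\in\Dy_j$ be at distance $\lesssim r=r_j$, with time projections at least $r^\alpha$ apart. Then
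\[
\Pi[\Theta;\,\pi\in Q]\gtrsim\frac1{r\,m(Q)}\int_Q\int_{Q'}\big(f(\xi')-f(\xi)\big)_+^2\,dm(\xi')\,dm(\xi).
\]
\end{lemma}

\begin{proof}
By time reversal, assume that $Q$ is the earlier cube. Choose $t_1<t_2$ that divide the time gap between $Q$ and $Q'$ into three comparable parts, outside the null set of times where \eqref{eq:Mdef} fails. Consider paths with $a<t_1<t_2<b$, and cut them at $t_1$ and $t_2$.

Place the path so that its first part touches the graph. By \eqref{eq:Mdef}, its position $x_1$ at time $t_1$ and the contact point $\xi$ of the first part have law $\M((t_1,x_1),\xi)\,dx_1\,dm(\xi)$. Given the position $X_2=(t_2,x_2)$, the minimum $\lambda$ of $\delta$ on the last part and its location $\xi'$ have law $\hat\M(X_2-\lambda e_n,\xi')\,d\lambda\,dm(\xi')$.

We have $|f(\xi')-f(\xi)|\le Cr$ on $Q\times Q'$. Restrict to $\xi\in Q$, $\xi'\in Q'$ and $0<\lambda<Cr$. Restrict $x_1,x_2$ to a ball of radius $r$ at a height $C_0r$ above $Q$, with $C_0\gg C$, and let the middle part stay in the doubled ball. Then $\pi=\xi$ and $\hgt(\xi')=\lambda$. The middle part has density $\gtrsim r^{-n}$. By Proposition~\ref{prop:M}, $\M\gtrsim r^{-n}/\hat U(\zeta_Q;r)$ and $\hat\M\gtrsim r^{-n}/U(\zeta_Q;r)$. After integration in $x_1$ and $x_2$, the law of $(\xi,\xi',\lambda)$ is therefore at least
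\[
\frac{c\,dm(\xi)\,dm(\xi')\,d\lambda}{r^n\,U(\zeta_Q;r)\,\hat U(\zeta_Q;r)}\asymp\frac{dm(\xi)\,dm(\xi')\,d\lambda}{r\,m(Q)} .
\]
By \eqref{eq:Theta}, $\Theta\ge(f(\xi')-f(\xi)-\lambda)_+$. Integrate in $\lambda$.
\end{proof}

\section{Solutions with singular boundary data}\label{sec:exist}

\subsection{Proof of Theorem~\ref{thm:cont}}

\emph{Step 1. Formula \eqref{eq:rep} defines a solution.} Let $h$ be bounded and Borel, let $F=\int\M(\cdot,\xi)h(\xi)\,dm(\xi)$, and let
\[
F_\ee(X)=\int_0^\ee F(X-\lambda e_n)\,d\lambda=\Pi_\zeta[h(\pi);\ z-\ee\le H<z].
\]
The event on the right says that the minimum of $\delta(Z)$ on $[0,\mathbf e]$ lies in $(0,\ee]$. Hence $F_\ee(X)=\Ex_X[e^{-\tau}F_\ee(Z_\tau)]$ for every stopping time $\tau$ not larger than the entrance time in $\{\delta\le\ee\}$. Mollifying and applying Dynkin's formula, we get $(\partial_t+\Ls+1)F_\ee=0$ in $\{\delta>\ee\}$.

By Corollary~\ref{cor:M}, $|F|\le\|h\|_\infty\partial_{x_n}U$. So $F$ is locally bounded in $\Omega$, and $\int|F|\,dz\le\|h\|_\infty$ on vertical lines. Letting $\ee\to0$ in $F_\ee/\ee$, we see that $e^tF$ solves the equation in distributions. We now apply the interior H\"older estimate for bounded solutions with bounded right-hand side \cite{CLD} to cut-off mollifications of $e^tF$. The part that is cut off contributes a bounded right-hand side. Hence $e^tF$ has a continuous representative in $\Omega$.

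The choice $h=1$ gives $u^\star$, and its bounds are those of Corollary~\ref{cor:M}.

\emph{Step 2. Boundary values.} We have $\Heat[h]/u^\star=\int h\,d\omega^X$, where
\[
d\omega^X=\M(X,\cdot)\,dm\,/\,\partial_{x_n}U(X)
\]
is a probability measure. This holds for almost every $X$, and the bounds below extend to every $X$ by continuity. By \eqref{eq:tail},
\begin{equation}\label{eq:omega}
\omega^X(\{\rho\ge D\})\lesssim\delta(X)/D\qquad\text{if }\delta(X)\le1 .
\end{equation}
Thus $\E\Heat[h]=h$ uniformly for $h\in C_c(\Gamma)$. Also $\Heat[h]$ vanishes before the support of $h$.

\emph{Step 3. Uniqueness.} Let $u$ be the difference of two solutions, and let $\ee>0$. Then $u-\ee u^\star\le0$ for early times and on $\{\delta<\delta_0\}$, for some $\delta_0>0$. A fine mollification of $u-\ee u^\star$ solves the equation in $\{\delta>\delta_0/2\}$, and it is nonpositive outside this set and for early times. It is bounded with its derivatives up to any finite time. By Dynkin's formula it is nonpositive everywhere. So $u\le0$, and likewise $u\ge0$.\qed

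\subsection{Equivalence of (b) and (c)}

Assume (b), with exponent $q$. Unit cubes have measure $m\asymp1$, so the reverse H\"older inequality holds on all balls. Let $\|\zeta-\xi_0\|<\delta=\delta(X)<1$ and $B_j=B(\xi_0,C2^j\delta)$. The set where $\rho\asymp2^j\delta$ lies in $B_j$ and has $\omega^X$-measure $\lesssim2^{-j}$. We have
\[
m(B_j)\lesssim\rho^{n-1}(1+\rho)^\alpha\,U(\zeta;\rho)\,\hat U(\zeta;\rho),\qquad U(\zeta;\rho)\lesssim2^{j\alpha}U(X).
\]
So on that set \eqref{eq:tail} gives $d\omega^X/dm\lesssim2^{2j\alpha}/m(B_j)$. Since $2\alpha<4$, H\"older's inequality yields
\[
\int|h|\,d\omega^X\lesssim\sum_{j\ge0}2^{-5j/6}\,2^{4j/6}\Big(\fint_{B_j}|h|^6\,dm\Big)^{1/6}\lesssim\big(\mathsf M(|h|^{6q'})(\xi_0)\big)^{1/(6q')},
\]
where $\mathsf M$ is the Hardy--Littlewood maximal operator on $\Gamma$. This proves (c) for every $p>6q'$.

Conversely, assume (c). Let $0\le h\in C_c(B)$, where $B$ has radius $r\le1$. Take points $X$ with $r/4<\delta(X)<r/2$ above a translate of $B$ that is later by a time $Cr^\alpha$. The lower bound in Proposition~\ref{prop:M} gives $\int h\,d\omega^X\gtrsim\fint_Bh\,dm$. Hence $\mathcal N(\Heat[h]/u^\star)\gtrsim\fint_Bh\,dm$ on a ball of radius $r$. By (c), $\fint_Bh\,dm\lesssim(\fint_Bh^p\,d\zeta)^{1/p}$. By duality, (b) holds with $q=p'$.

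The last assertion of Theorem~\ref{thm:main} follows by density. Indeed, (c) controls $\Heat[h]$ on $\{\delta<1\}$, both locally uniformly and in $L^1$ up to the boundary. On $\{\delta\ge1\}$, \eqref{eq:tail} and the reverse H\"older inequality give $|\Heat[h]|\lesssim e^t\|h\|_{L^p}$. Almost everywhere convergence follows in the usual way from (c) and the case of continuous data.

\section{Translating the boundary}\label{sec:transl}

Fix a smooth even probability density $\vartheta$ on $\Gamma$, supported in $B(0,1)$ and positive on $\overline{B(0,1/2)}$. Let $\vartheta_j(t,x')=2^{jd}\vartheta(2^{j\alpha}t,2^jx')$, and set
\[
b_j=2^j\!\int\vartheta_j(v)\,\Delta_v\psi\,dv,\qquad\beta_j^2=4^j\!\int\vartheta_j(v)\,|\Delta_v\psi|^2\,dv,\qquad D_{i,J}=\sum_{i\le j<J}b_j .
\]
Then $|b_j|\le\beta_j\le2\Lambda$, and $b_j$ has Lipschitz constant $\lesssim2^j$. Condition \eqref{eq:reg} is equivalent to a uniform bound for $\fint_B\sum_{j\ge i}\beta_j^2$ over the balls $B$ of radius $r_i\le1$. Because $\alpha\ge1$, a smooth cut-off at scale $r$ has Lipschitz constant $\lesssim1/r$ for $\|\cdot\|$, and its second differences are $O(\|v\|^2/r^2)$.

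Throughout this section $B$ is a ball of radius $R=r_i\le1$, and $J>i$. We put $B^*=C_*B$, where $C_*$ is a large constant depending only on $n$. We apply the results of Section~\ref{sec:contact} with
\[
\psi_1=\psi(\cdot-v),\qquad f=f_v=\psi(\cdot-v)-\psi,
\]
so that $0\le\Theta\le2\Lambda\|v\|$. The basic quantities are
\[
I(v)=\Pi[\Theta;\ \pi\in B^*\text{ or }\pi_1\in B^*],\qquad\mathcal I=\sum_{i\le j<J}2^j\int\vartheta_j(v)\,I(v)\,dv .
\]

\subsection{The three inequalities}

\begin{proposition}\label{prop:I}
Let $\chi$ be a smooth cut-off with $1_{2B^*}\le\chi\le1_{3B^*}$. Then
\[
\mathcal I\lesssim m(B)+\Big|\int\chi\,D_{i,J}\,dm\Big| .
\]
\end{proposition}

\begin{proof}
Let $\|v\|\le r=r_j\le R$. We have $\Delta_v\psi=f_v(\cdot+v)-f_v$, and both $\pi$ and $\pi_1-v$ have law $m$. Therefore
\[
\int\chi\,\Delta_v\psi\,dm=\Pi[\chi(\pi)\Theta]+\Pi\big[(\chi(\pi_1-v)-\chi(\pi))\,f_v(\pi_1)\big].
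\]
Apply \eqref{eq:move} with $\kappa=3\Lambda r$. For $D\le R$, the paths with $\pi$ or $\pi_1$ in $4B^*$ and $\|\pi_1-\pi\|\ge D$ have measure $\lesssim m(B)r/D$. Since $|f_v|\lesssim r$, the last term above is $O(m(B)\,r^2R^{-1}\log(2R/r))$. For the same reason, $I(v)\le\Pi[\chi(\pi)\Theta]+Cm(B)r^2/R$. Multiply by $2^j\vartheta_j(v)$, integrate in $v$ and sum in $j$. The errors add up to $O(m(B))$.
\end{proof}

Let $\Phi_j=\vartheta_j*\vartheta_{j+1}*\cdots$. This is a smooth even probability density, supported in $B(0,2r_j)$, and it is a dilate of $\Phi_0$. Put $w_j=\Phi_j*m$. Then $w_j=\vartheta_j*w_{j+1}$, and doubling gives $w_j(\zeta)\asymp\langle m\rangle_{B(\zeta,r_j)}$.

\begin{proposition}\label{prop:ent}
We have $\displaystyle\int_Bw_J\log\Big(2+\frac{w_J}{\langle m\rangle_B}\Big)\,d\zeta\lesssim m(B)+\mathcal I$.
\end{proposition}

\begin{proof}
Let $\|v\|\le r=r_j\le R$.

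\emph{Step 1.} Let $\phi$ and $a\ge0$ be bounded and supported in $B^*$, and suppose that
\[
|\phi(\zeta)-\phi(\xi)|\le(a(\zeta)+a(\xi))\min(1,\|\zeta-\xi\|/r).
\]
We claim that for every $\lambda>0$,
\begin{equation}\label{eq:coco}
\Big|\int\phi\,d(m_1-m)\Big|\lesssim\lambda\,\frac{I(v)}r+\frac1\lambda\int a^2\,d(m+m_1).
\end{equation}
The left-hand side is at most $\Pi[(a(\pi)+a(\pi_1))\,\varsigma]$, where $\varsigma=\min(1,\|\pi_1-\pi\|/r)$. By symmetry it suffices to bound $\Pi[a(\pi)\varsigma]$.

Split according to $2^{-l}\le\varsigma<2^{1-l}$, $l\ge0$, and let $\kappa_l=2^{-l}r\,a(\pi)/\lambda$. Where $\Theta\ge\kappa_l$ we have $a(\pi)\varsigma\le2\lambda\Theta/r$, and these parts add up to at most $2\lambda I(v)/r$. Where $\Theta<\kappa_l$, apply \eqref{eq:move} with $D=2^{-l}r$ on the dyadic level sets of $a$. This gives a contribution $\lesssim2^{-l}\lambda^{-1}\int a^2\,dm$. Summing in $l$ proves \eqref{eq:coco}.

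\emph{Step 2.} Write $w=w_{j+1}$ and $y=1_{2B}\,(w(\cdot-v)-w)/w$. Take
\[
\phi=\Phi_{j+1}*y,\qquad a(\zeta)=C\fint_{B(\zeta,2r)}|y| .
\]
Then $\int\phi\,d(m_1-m)=\int y^2w$, and $\int a^2\,d(m+m_1)\lesssim\int y^2w$ by doubling. With $\lambda$ a large constant, \eqref{eq:coco} gives
\begin{equation}\label{eq:fisher}
\int_{2B}\frac{(w_{j+1}(\cdot-v)-w_{j+1})^2}{w_{j+1}}\,d\zeta\lesssim2^jI(v).
\end{equation}

\emph{Step 3.} Let $F(x)=x\log(x/\langle m\rangle_B)$. Then $F(x')-F(x)-F'(x)(x'-x)\le(x'-x)^2/x$. Since $w_j=\vartheta_j*w_{j+1}\asymp w_{j+1}$, and a variance is at most a second moment about any value,
\[
\vartheta_j*F(w_{j+1})-F(w_j)\lesssim\int\vartheta_j(v)\,\frac{(w_{j+1}(\cdot-v)-w_{j+1})^2}{w_{j+1}}\,dv .
\]
Integrate against a smooth cut-off $1_B\le\chi_0\le1_{2B}$ and use \eqref{eq:fisher}:
\[
\int\chi_0\big(F(w_{j+1})-F(w_j)\big)\le C2^j\!\int\vartheta_j\,I\,dv+\int(\chi_0-\vartheta_j*\chi_0)\,F(w_{j+1}).
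\]
On $3B$ we have $w_{j+1}\lesssim2^{(j-i)d}\langle m\rangle_B$, so $\int_{3B}|F(w_{j+1})|\lesssim(j-i+1)\,m(B)$. The last term is therefore $O(2^{i-j}(j-i+1)\,m(B))$. Sum over $i\le j<J$, and use $w_i\asymp\langle m\rangle_B$ on $2B$ and $F\ge-\langle m\rangle_B$.
\end{proof}

For $Q\in\Dy_j$ let $Q^*$ be a ball of radius $\asymp r_j$ containing the $3r_j$-neighbourhood of $Q$. Define
\[
o(Q)^2=4^j\int\vartheta_j(v)\,\inf_{c\in\re}\fint_{Q^*}|f_v-c|^2\,dm\,dv .
\]

\begin{proposition}\label{prop:osc}
We have $\displaystyle\sum_{i\le j<J}\ \sum_{Q\in\Dy_j,\ Q\cap B\ne\emptyset}o(Q)^2\,m(Q)\lesssim\mathcal I$.
\end{proposition}

\begin{proof}
Given $Q\in\Dy_j$, choose $Q'\in\Dy_j$ at distance $\lesssim r_j$ and later, by at least $r_j^\alpha$, than every $Q''\in\Dy_j$ that meets $Q^*$. Apply Lemma~\ref{lem:lower} to the pairs $(Q',Q'')$ and $(Q'',Q')$, and let $c=\fint_{Q'}f_v\,dm$. We get
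\[
\int_{Q^*}|f_v-c|^2\,dm\lesssim r_j\,\Pi[\Theta;\ \pi\in B(\zeta_Q,Cr_j)].
\]
These balls have bounded overlap and lie in $B^*$. So the sum over $Q$ is $\lesssim r_jI(v)$.
\end{proof}

\subsection{Square function estimates}

The \emph{flatness} of $\psi$ on $B$ is $a(B)=R^{-1}\inf_\ell\sup_{5B}|\psi-\ell|\lesssim1$, where $\ell$ ranges over the affine functions of $(t,x')$. We shall use the following consequence of the Arzel\`a--Ascoli theorem. For every $\eta>0$ there is $\ee>0$ such that
\begin{equation}\label{eq:flat}
r^{-2}\fint_{B(\zeta,r)}\fint_{\|v\|<r}|\Delta_v\psi|^2\le\ee\quad\Longrightarrow\quad\inf_\ell\sup_{B(\zeta,r)}|\psi-\ell|\le\eta r .
\end{equation}

\begin{lemma}\label{lem:LP}
With sums over $i\le j<J$,
\[
\fint_B|D_{i,J}|^2\lesssim a(B)+\fint_{3B}\sum_j\beta_j^2,\qquad\qquad\fint_B\sum_j\beta_j^2\lesssim1+\fint_{3B}\sum_j|\vartheta_j*b_j|^2 .
\]
\end{lemma}

\begin{proof}
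By scaling we take $i=0$. Let $\ell$ be optimal for $a=a(B)$, let $1_{2B}\le\chi\le1_{3B}$ be smooth, and put $G=\chi(\psi-\ell)$. For $\|v\|\le1$ we have $\Delta_vG=\Delta_v\psi$ on $B$. Everywhere, the product rule gives
\[
\Delta_vG=\chi\,\Delta_v\psi+O\big(\|v\|\min(\|v\|,a)\big)1_{4B}.
\]
The squared errors add up over the scales to $\sum_j\min(2^{-j},a)^2\lesssim a$. It thus suffices to prove global versions of both inequalities for $G$.

In the Fourier variable $(\tau,k)$, the map $G\mapsto b_j$ has multiplier $2^je_j$, where
\[
e_j\asymp\min\big(1,(2^{-j\alpha}|\tau|+2^{-j}|k|)^2\big).
\]
Also $\|\beta_j\|_2^2\asymp\int4^je_j^2|\hat G|^2$. Let $\Xi=\|(\tau,k)\|$. Up to constants, $2^je_j$ grows geometrically until $2^j\asymp\Xi$ and then decays geometrically. Hence $(\sum_j2^je_j)^2\lesssim\sum_j4^je_j^2$, which gives the first inequality.

For the second we claim that
\[
\sum_{j<J}4^je_j^2\lesssim\min(\Xi,2^J)^2\lesssim1+4^{J-1}e_{J-1}^2+\sum_{j<J}4^je_j^2\,|\hat\vartheta_j|^2 .
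\]
The last step is clear if $\Xi\le1$ or $\Xi\ge c2^J$. Otherwise choose $j<J$ such that $2^{-j}\Xi$ is a small constant, so that $|\hat\vartheta_j|\ge1/2$. Finally, for $G$ we have $\|G\|_2+\|b_{J-1}\|_2\lesssim1$, and $\vartheta_j*b_j$ differs from $\chi$ times the same expression for $\psi$ by $O(2^{-j})1_{5B}$.
\end{proof}

\begin{lemma}\label{lem:JN}
Let $0<\eta\lesssim1$. Suppose that $a(B')\le\eta$ and $\fint_{3B'}\sum_{l\le j<J}\beta_j^2\le N$ for all balls $B'$ centred in $4B^*$ with radius $r_l$, $l\ge i$. Then
\[
\fint_{3B^*}\exp\big(c\,|D_{i,J}|\,(N+\eta)^{-1/2}\big)\,d\zeta\lesssim1 .
\]
\end{lemma}

\begin{proof}
Consider a cube in $\Dy_l$, $l\ge i$, contained in $4B^*$. By Lemma~\ref{lem:LP}, the terms $j\ge l$ of $D_{i,J}$ have a sum with mean square $\lesssim N+\eta$ on it. Since $|b_j|\lesssim\eta$, the terms $j<l$ oscillate on it by at most $C\sum_{j<l}\min(2^{j-l},\eta)\lesssim\eta^{1/2}$. For $l=i$ there are no such terms. Apply the John--Nirenberg inequality on the cubes of $\Dy_i$ that meet $3B^*$.
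\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It remains to show that (a) and (b) are equivalent.

\subsection{Necessity of the Carleson condition}

Assume (b). In this subsection constants may depend on those in (b). Let $N_J$ be the supremum of $\fint_B\sum_{i\le j<J}\beta_j^2$ over all $i\ge0$ and all balls $B$ of radius $r_i$. It is finite, and we must bound it independently of $J$.

By Lemma~\ref{lem:JN} and the reverse H\"older inequality, $|\int\chi D_{i,J}\,dm|\lesssim(1+N_J)^{1/2}m(B)$. Propositions~\ref{prop:I} and~\ref{prop:osc} then give, for every dyadic cube $Q_0$,
\[
\sum_{Q\subset Q_0,\ r(Q)>r_J}o(Q)^2\,m(Q)\lesssim(1+N_J)^{1/2}\,m(Q_0).
\]
By Chebyshev's inequality and (b), the corresponding sum $\sum o(Q)^21_Q$ is at most $C(1+N_J)^{1/2}$ on half of $Q_0$, in the sense of Lebesgue measure. This holds for every $Q_0$. The John--Nirenberg--Str\"omberg lemma for Carleson sums \cite{DS} turns such a bound into a bound on averages:
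\begin{equation}\label{eq:oLeb}
\sum_{Q\subset Q_0,\ r(Q)>r_J}o(Q)^2\,|Q|\lesssim(1+N_J)^{1/2}\,|Q_0| .
\end{equation}

Since $w$ belongs to some class $A_p$, there is $\nu\in(0,1)$ such that
\[
\Big(\fint_{Q^*}|F|^\nu\,d\zeta\Big)^{1/\nu}\lesssim\Big(\fint_{Q^*}|F|^2\,dm\Big)^{1/2}\qquad\text{for all }F .
\]
We apply this to $F=f_v-c$, recalling that $\Delta_v\psi=f_v(\cdot+v)-f_v$. On a probability space, H\"older's inequality gives $\|F\|_1\le C_\ee\|F\|_\nu+\ee\|F\|_2$ for every $\ee>0$. So for $\zeta\in Q\in\Dy_j$,
\[
|\vartheta_j*b_j(\zeta)|^2\lesssim\Big(2^j\!\int\vartheta_j(v)\fint_{B(\zeta,r_j)}|\Delta_v\psi|\,dv\Big)^2\lesssim C_\ee^2\,o(Q)^2+\ee^2\fint_{B(\zeta,r_j)}\beta_j^2 .
\]
The second inequality of Lemma~\ref{lem:LP} and \eqref{eq:oLeb} now give
\[
N_J\lesssim1+C_\ee^2(1+N_J)^{1/2}+\ee^2N_J .
\]
Taking $\ee$ small, we get $N_J\lesssim1$. This proves (a).\qed

\subsection{Sufficiency for small constants}

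\begin{lemma}\label{lem:small}
There are $C_1=C_1(n)$ and $\ee_0=\ee_0(n,s,\Lambda)>0$ with the following property. Let $P$ be a dyadic cube, and suppose that the average in \eqref{eq:reg} is at most $\ee_0$ for all balls contained in $B(\zeta_P,C_1r(P))$. Then $m=w\,d\zeta$ on $P$, and $\fint_P\log(\langle m\rangle_P/w)\,d\zeta\lesssim1$.
\end{lemma}

\begin{proof}
Fix $J$. Let $\mathcal B$ be the family of balls $B(\zeta,R)$ with dyadic radius $r_J\le R\le r(P)$ and
\[
\|\zeta-\zeta_P\|+6C_*R\le12C_*\,r(P).
\]
Let $\mathcal E<\infty$ be the supremum over $B\in\mathcal B$ of
\[
\frac1{m(B)}\int_Bw_J\log\Big(2+\frac{w_J}{\langle m\rangle_B}\Big).
\]
For $R=r_J$ this quantity is $\lesssim1$. Let $B\in\mathcal B$ have radius $R=r_i>r_J$. Then $3B^*$ is covered by a bounded number of balls of $\mathcal B$ of radius $R/2$. By doubling,
\[
\int_{3B^*}w_J\log(2+w_J/\langle m\rangle_B)\lesssim(1+\mathcal E)\,m(B).
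\]

Let $\lambda>0$ be small. If $C_1$ is large and $\ee_0$ is small, \eqref{eq:flat} and Lemma~\ref{lem:JN} give $\fint_{3B^*}e^{|D_{i,J}|/\lambda}\lesssim1$, with a constant independent of $\lambda$. The function $\chi D_{i,J}$ has Lipschitz constant $\lesssim2^J$. So replacing $m$ by $w_J\,d\zeta$ changes its integral by $O(m(B))$. Young's inequality $xy\le x\log(2+x)+e^y$, with $x=w_J/\langle m\rangle_B$ and $y=|D_{i,J}|/\lambda$, gives
\[
\Big|\int\chi D_{i,J}\,dm\Big|\lesssim(1+\lambda\mathcal E)\,m(B).
\]
By Propositions~\ref{prop:I} and~\ref{prop:ent}, $\mathcal E\lesssim1+\lambda\mathcal E$. We fix $\lambda$ so small that $\mathcal E\lesssim1$.

Now let $J\to\infty$. Then $m=w\,d\zeta$ on $P$, and $\fint_Qw\log(2+w/\langle m\rangle_Q)\lesssim\langle m\rangle_Q$ for all dyadic $Q\subset P$. This is one of the characterisations of dyadic $A_\infty$ on $P$, and the conclusion is another.
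\end{proof}

\subsection{Sufficiency in general}

Assume (a). We shall choose, in this order, a large constant $C_2=C_2(n)$ and small constants $\eta$ and $\ee$ depending only on $n,s,\Lambda$. For a dyadic cube $Q$, put
\[
c(Q)=r(Q)^{-2}\fint_{B(\zeta_Q,C_2r(Q))}\fint_{\|v\|<C_2r(Q)}|\Delta_v\psi|^2 .
\]
By (a), $\sum_{Q\subset Q_0}c(Q)|Q|\le N|Q_0|$ for some $N<\infty$ and all dyadic $Q_0$. Fix $Q_0$ and a generation $J$ with $r_J<r(Q_0)$.

\emph{Step 1. Stopping time.} For a dyadic cube $P$ with $r(P)>r_J$, let
\[
\mathcal T(P)=\Big\{Q\subset P:\ r(Q)>r_J,\ \sum_{Q\subset Q'\subset P}c(Q')\le\ee\Big\}.
\]
The maximal dyadic subcubes of $P$ that are not in $\mathcal T(P)$ form a partition of $P$. Keep those that belong to $\Dy_J$, and replace each of the others by its children. Call the resulting cubes the \emph{successors} of $P$. Starting from $Q_0$, iterate until only cubes of $\Dy_J$ remain.

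Along a chain of successors, each step except possibly the last uses up more than $\ee$ of the sum $\sum_Qc(Q)1_Q$. So the cubes $P$ with $r(P)>r_J$ that occur in the construction satisfy
\begin{equation}\label{eq:pack}
\sum_P|P|\le(1+N/\ee)\,|Q_0| .
\end{equation}
We claim that for each of them
\begin{equation}\label{eq:claim}
\sum_{P'\text{ successor of }P}|P'|\,\log\frac{\langle m\rangle_P}{\langle m\rangle_{P'}}\lesssim|P| .
\end{equation}
If $\mathcal T=\mathcal T(P)$ is empty, this follows from doubling. Assume that it is not.

\emph{Step 2. A flat graph lying above $\psi$.} The function
\[
\varrho(\zeta)=\min_{Q\in\mathcal T}\big(r(Q)+\|\zeta-\zeta_Q\|\big)
\]
is positive and $1$-Lipschitz. Let $\mathcal U=B(\zeta_P,3C_1r(P))$. If $\zeta\in\mathcal U$ and $\varrho(\zeta)/10\le r\lesssim r(P)$, there is $Q\in\mathcal T$ with
\begin{equation}\label{eq:nearQ}
r(Q)\asymp r,\qquad\|\zeta-\zeta_Q\|\lesssim r .
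\end{equation}
Indeed, take a cube at which the minimum is attained, or one of its ancestors. The constants here depend only on $n$, and we take $C_2$ large compared with them.

Let $\{\phi_l\}$ be a smooth Whitney partition of unity on $\mathcal U$, of bounded overlap, with $\phi_l$ adapted to $B(\zeta_l,\varrho_l/10)$, where $\zeta_l\in\mathcal U$ and $\varrho_l=\varrho(\zeta_l)$. If $\ee$ is small, \eqref{eq:nearQ} and \eqref{eq:flat} give affine functions $\ell_l$ with $|\psi-\ell_l|\le\eta\varrho_l$ on $B(\zeta_l,\varrho_l)$. Define
\[
\tilde\psi=\sum_l\phi_l\,(\ell_l+\eta\varrho_l)\qquad\text{on }\mathcal U .
\]
Neighbouring functions $\ell_l$ differ by $O(\eta\varrho_l)$ on a ball of radius $\asymp\varrho_l$. Hence
\begin{equation}\label{eq:tilde}
0\le\tilde\psi-\psi\lesssim\eta\varrho,\qquad|\Delta_v\tilde\psi|\lesssim\eta\|v\|^2/\varrho\quad\text{if }\|v\|\le\varrho/10 .
\end{equation}
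Also $\tilde\psi$ has Lipschitz constant $\lesssim1$, uniformly in $\eta\le1$. At distances below $\varrho/10$ this follows from its smoothness, and at larger distances from the first bound in \eqref{eq:tilde}. Extend $\tilde\psi$ to $\Gamma$ with the same Lipschitz constant, and let $\tilde m$ be its contact measure.

We estimate the average in \eqref{eq:reg} for $\tilde\psi$ on a ball $B\subset B(\zeta_P,C_1r(P))$. By \eqref{eq:tilde}, the region $\|v\|\le\varrho(\zeta)/10$ contributes $O(\eta^2)$. In the remaining region we have $\varrho(\zeta\pm v)\le11\|v\|$ and
\[
|\Delta_v\tilde\psi(\zeta)|\le|\Delta_v\psi(\zeta)|+C\eta\big(\varrho(\zeta)+\varrho(\zeta+v)+\varrho(\zeta-v)\big).
\]
After a translation in $\zeta$, each of the terms with $\varrho$ contributes $O(\eta^2)$, because $\int_{\|v\|\gtrsim\varrho}\varrho^2\|v\|^{-d-2}\,dv\lesssim1$. By \eqref{eq:nearQ}, the term with $\Delta_v\psi$ contributes at most
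\[
\frac C{|B|}\sum_{Q\in\mathcal T,\ Q\subset CB}c(Q)\,|Q|\lesssim\ee,
\]
since $\sum_{Q\in\mathcal T}c(Q)1_Q\le\ee$. For $\eta$ and $\ee$ small, Lemma~\ref{lem:small} therefore applies to $\tilde\psi$ on $P$. With Jensen's inequality, it gives \eqref{eq:claim} with $\tilde m$ in place of $m$.

\emph{Step 3. Comparison.} Let $Q\in\mathcal T$ and $A_Q=A(\zeta_Q,r(Q))$. By \eqref{eq:m} and \eqref{eq:S3},
\[
\frac{m(Q)}{m(P)}\asymp\Big(\frac{r(Q)}{r(P)}\Big)^{n-1}S(A_Q,r(P))\,\hat S(A_Q,r(P)).
\]
The same formula holds for $\tilde\psi$. Since $0\le\tilde\psi(\zeta_Q)-\psi(\zeta_Q)\lesssim r(Q)$, its reference point has height $\asymp r(Q)$ in $\Omega$. By \eqref{eq:S1}, both survival probabilities are comparable to expected exit times that depend only on the graph over $B(\zeta_Q,2r(P))\subset\mathcal U$. These exit times decrease when the graph is raised. Hence
\[
\frac{\tilde m(Q)}{\tilde m(P)}\lesssim\frac{m(Q)}{m(P)} .
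\]
Every successor of $P$ has an ancestor in $\mathcal T$ at most two generations above it. By doubling, the same inequality holds for the successors. This proves \eqref{eq:claim}.

\emph{Step 4. Conclusion.} Sum \eqref{eq:claim} over $P$. The logarithms telescope, and \eqref{eq:pack} gives
\[
\sum_{Q\in\Dy_J,\ Q\subset Q_0}|Q|\,\log\frac{\langle m\rangle_{Q_0}}{\langle m\rangle_Q}\lesssim(1+N)\,|Q_0| .
\]
So the functions $\sum_{Q\in\Dy_J}\langle m\rangle_Q1_Q$ satisfy the reverse Jensen inequality on all dyadic cubes, uniformly in $J$. They therefore satisfy a uniform dyadic reverse H\"older inequality. Letting $J\to\infty$ and using doubling, we obtain (b).\qed

\section{Examples}\label{sec:ex}

\subsection{Proof of Corollary~\ref{cor}}

(i) For a Lipschitz function $G$ on $\re^k$ with compact support, Plancherel's theorem gives
\[
\iint|\Delta_vG|^2\,|v|^{-k-2}\,dv\,dx\asymp\|\nabla G\|_2^2 .
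\]
After a cut-off, this proves \eqref{eq:reg}. We take $k=n$ when $\alpha=1$, and $k=n-1$ when $\psi$ does not depend on $t$.

(ii) For $\alpha>1$, the function $\psi(t)=\sum_{j\ge1}2^{-j}\cos(2^{j\alpha}t)$ is Lipschitz for $\|\cdot\|$. If $v=(\tau,v')$, the mean of $|\Delta_v\psi|^2$ over $t\in\re$ is $\frac12\sum_j4^{-j}(2-2\cos(2^{j\alpha}\tau))^2$. Each term contributes $\gtrsim1$ to the integral against $\|v\|^{-d-2}$ over $\|v\|<1$. So $\psi$ is not regular.

(iii) By \eqref{eq:m}, $m(Q)\asymp r(Q)^{n-1+\gamma+\hat\gamma}$ for all dyadic cubes. Additivity forces $\gamma+\hat\gamma=\alpha$. Then $m$ is comparable to Lebesgue measure, and (b) holds.\qed

\subsection{A Cantor staircase: proof of Theorem~\ref{thm:cantor}}

Take an integer $b\ge100$ with $b^\gamma>8$. Let $\mathcal C\subset[0,1]$ be the self-similar Cantor set with $b$ equally spaced pieces of ratio $b^{-\alpha}$, containing $0$ and $1$. Let $F$ be the distribution function of its natural probability measure, which is Ahlfors regular of dimension $1/\alpha$. Set
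\[
\psi(t)=\lambda F(-t),
\]
with $\lambda$ large, to be chosen.

The function $\psi$ is Lipschitz for $\|\cdot\|$. Also $\Delta_v\psi=0$ unless $\operatorname{dist}(-t,\mathcal C)\le\|v\|^\alpha$. For $\|v\|<r$, these times fill a proportion $O((\|v\|/r)^{\alpha-1})$ of any interval of length $r^\alpha$. Since $\alpha>1$, $\psi$ is regular.

Start $Z$ at $X_z=(0,ze_n)$. At time $\tau$ the graph is at level $\lambda F(\tau)$. Let $y_\tau$ be the last coordinate of $Y_\tau$. For a word $\mathbf i$ of length $k$ in the letters $0,\dots,b-1$, let $\tau_{\mathbf i}$ be the left endpoint of the corresponding interval of generation $k$. Define
\[
J_{\mathbf i}=\big\{z:\ z+y_{\tau_{\mathbf i}}-\lambda F(\tau_{\mathbf i})\in\lambda b^{-k}[\tfrac13,\tfrac23]\big\}.
\]
Call the word $\mathbf il$ \emph{good} if $b/3+1\le l\le2b/3-1$ and
\[
|y_\tau-y_{\tau_{\mathbf i}}|\le\lambda b^{-k-1}/12\qquad\text{for }\tau_{\mathbf i}\le\tau\le\tau_{\mathbf il}.
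\]
This time interval has length at most $b^{-k\alpha}$. So for $\lambda$ large, depending on $b$ but not on $k$, the last event has probability at least $1/2$. Along one word these events are independent.

We have $F(\tau_{\mathbf il})=F(\tau_{\mathbf i})+lb^{-k-1}$. Hence the intervals $J_{\mathbf il}$, for good words $\mathbf il$, are disjoint and contained in $J_{\mathbf i}$. Moreover, for $z\in J_{\mathbf il}$ the path stays above the graph during $[\tau_{\mathbf i},\tau_{\mathbf il}]$.

The expected number of words of length $k$ all of whose nonempty prefixes are good is at least $(b/4)^k2^{-k}$. Each contributes an interval of length $\lambda b^{-k}/3$. Let $E_k$ be the event that $Z$ enters $\{\delta\le\lambda b^{-k}\}$ no later than time $1$ and before leaving $\Omega$. We have shown that
\[
\int_{\lambda/3}^{2\lambda/3}\Pb_{X_z}(E_k)\,dz\ge\frac\lambda3\,8^{-k}.
\]

Let $u\ge0$ be a solution, and let $\tau$ be the minimum of $1$ and the entrance time above. Mollification, It\^o's formula and Fatou's lemma give $u(X_z)\ge\Ex_{X_z}[u(Z_\tau)]$. If $u$ satisfied the lower bound in the theorem, then for large $k$
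\[
\int_{\lambda/3}^{2\lambda/3}u(X_z)\,dz\ge\frac{c\lambda}3\,(\lambda b^{-k})^{-\gamma}\,8^{-k}.
\]
The right-hand side tends to infinity, which contradicts the continuity of $u$ in $\Omega$.\qed

\section{Comments, extensions and open problems}

\begin{itemize}
\item Time reversal preserves (a). Hence the forward and the adjoint problems are solvable in some $L^p$ for exactly the same graphs, and this class does not depend on the kernel $K$.

\item In a cylinder $U=\hat U$, and \eqref{eq:m} reads $(U(\zeta;r)/r^s)^2\asymp\langle m\rangle_{B(\zeta,r)}$. So (b) gives a reverse H\"older inequality, with an exponent larger than $2$, for $U/\delta^s$ on the surfaces parallel to the boundary. This is an estimate of the kind proved in \cite{CFR} for homogeneous kernels. For moving graphs, it is the product $U\hat U/\delta^{2s}$ that has this behaviour.

\item We have not determined the best $p$ in (c). For $L^p$ data we have proved existence, estimates and convergence, but not uniqueness in the class defined by the maximal function. For homogeneous kernels, $s>1/2$ and regular $\psi$, we also leave open whether $u^\star/\delta^{s-1}$ has a finite positive limit almost everywhere. Theorem~\ref{thm:cantor} only excludes a uniform bound.

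\item Two cases lie outside our setting. One is that of boundaries which are not graphs, where vertical translations are not available. The other is that of moving boundaries for $s<1/2$, where transport dominates diffusion at small scales.
\end{itemize}

\end{document}
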